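\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{conv}[subsubsection]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\title[Uniform parameterization by sorting]{Uniform parameterization of power-subanalytic sets by sorting monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cluckers, Pila and Wilkie showed that the members of a bounded family definable in $\R_{an}^{pow}$, or in a suitable reduct, have $C^r$-parameterizations whose size is polynomial in $r$. We give a short proof in the same generality. Besides Miller's preparation theorem, on which the original proof also rests, it uses linear elimination and the Cauchy inequalities.

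The argument also gives a better bound. For sets of dimension $m$ it needs $O((r\log r)^m)$ maps. If derivatives are normalized by factorials it needs $O((\log r)^m)$ maps, and this last order is optimal.
\end{abstract}

\maketitle

\section{Introduction}

We begin by describing the problem and the method informally, leaving exact formulations to Section 2.

A $C^r$-parameterization of an $m$-dimensional set $X\subset(0,1)^n$ is a finite collection of maps $(0,1)^m\to X$ which together are onto and whose derivatives up to order $r$ are bounded by $1$. Yomdin \cite{Y} and Gromov \cite{G} constructed these for semi-algebraic sets, and Pila and Wilkie \cite{PW} did so, uniformly in definable families, in any o-minimal expansion of the real field. Cluckers, Pila and Wilkie \cite[Theorem 2.1.3]{CPW} proved that in $\R_{an}^{pow}$, and in a class of reducts which includes $\R_{an}$ and the real field, the number of maps can be taken to be polynomial in $r$. This is the theorem that we reprove. (Their quasi-parameterization theorem is a separate result and is not considered here.)

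The proof in \cite{CPW} starts from Miller's preparation theorem \cite{M}, which extends results of Parusi\'nski \cite{P} and Lion and Rolin \cite{LR}. It passes through a pre-parameterization theorem, in which first derivatives of maps and of cell walls are controlled by inverting functions and taking limits along the walls. Higher derivatives are then estimated by Fa\`a di Bruno's formula. Later work mostly asks that the Taylor coefficients, rather than the derivatives, be bounded by $1$. With that normalization Van Hille refined the method of \cite{CPW} to obtain $O(r^{m^3})$ maps \cite{VH1} and then $O(r^m)$ maps \cite{VH2}; the latter gives $O(r^{2m})$ in the original normalization. Binyamini and Novikov \cite{BN} had obtained $O(r^m)$ for subanalytic sets from their theory of complex cells. That theory also gives polynomial dependence on the degree of a semi-algebraic set, about which we prove nothing; see \cite{Ca} for a recent extension.

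Our argument runs as follows. Preparation presents a definable set as a finite union of images, under analytic maps, of sets defined by inequalities between monomials. We regard each monomial on which the analytic map depends as a coordinate, and then \emph{put the coordinates in decreasing order} before decomposing into cells. The walls of each coordinate are now monomials in larger coordinates. As a result, in the usual map from a cube onto such a cell, a coordinate of size $y$ extends holomorphically to a distance comparable with $y$. Its $r$th power therefore has bounded derivatives up to order $r$. Finally, a cell of this kind is a power of another one with the same exponents, so the constants in the extension do not depend on $r$. No first derivatives have to be prepared and no formula for iterated derivatives is needed. By keeping track of the distance to the upper walls in the same estimate, we get $O((\log r)^m)$ maps in place of $O(r^m)$.

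Several ingredients are borrowed. The use of preparation, and of a power substitution followed by affine interpolation between the walls, comes from \cite{CPW}. Cells with monomial walls, and Cauchy estimates after a power substitution, are used in \cite{BN}. Replacing a map by its Taylor polynomial is a device of Yomdin. Lemma \ref{lem:mono} is a weak form of the parameterized rectilinearization of Cluckers and Miller \cite[Theorem 1.5]{CM}, which is stated there for $\R_{an}$; we prove it directly. The lower bound is a finite order version of the hyperbolic argument in \cite[\S1.2]{BN}. The sorting argument and the logarithmic bound are, as far as we know, new.

\section{Precise statements}

\subsection{$C^r$-parameterizations}

We work in the setting of \cite{CPW}.

\begin{conv}
Let $\mathcal F$ be a Weierstrass system and $K$ a subfield of its field of exponents, in the sense of \cite{M}. \emph{Definable} means definable, with real parameters, in the expansion of the real field by the restricted functions of $\mathcal F$ and the powers $x\mapsto x^\mu$ ($x>0$, $\mu\in K$).
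\end{conv}

The real field, $\R_{an}$ and $\R_{an}^{pow}$ are examples. We use only that the structure is o-minimal (see \cite{D} for cells, dimension and definable choice), that these powers are definable, and that Miller's theorem, quoted as Theorem \ref{thm:miller}, holds.

We write $\|\cdot\|$ for the maximum norm on $\C^N$. For a multi-index $\nu$ we put $|\nu|=\sum\nu_j$ and $\nu!=\prod\nu_j!$, and $f^{(\nu)}$ is the corresponding partial derivative of $f$.

\begin{defn}
An \emph{$r$-chart} of $X\subset(0,1)^n$ is an analytic map $\phi:(0,1)^m\to X$ such that $\|\phi^{(\nu)}(z)\|\le\nu!$ for all $z$ and all $|\nu|\le r$. If the same holds with $1$ in place of $\nu!$, we say that $\phi$ has \emph{$C^r$-norm at most $1$}.
\end{defn}

In both of the following theorems, $T\subset\R^k$ is definable and $\{X_t:t\in T\}$ is a definable family of nonempty subsets of $(0,1)^n$ of dimension at most $m$. The constants depend only on this family.

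\begin{thm}[Cluckers, Pila and Wilkie]\label{thm:cpw}
There are positive integers $c$ and $d$ such that for each integer $r\ge1$ there are $cr^d$ definable families, indexed by $t\in T$, of analytic maps
\[
\phi_{r,i,t}:(0,1)^m\to X_t\qquad(i=1,\dots,cr^d)
\]
which have $C^r$-norm at most $1$ and whose ranges cover $X_t$ for every $t$.
\end{thm}

We prove it in the following stronger form.

\begin{thm}\label{thm:log}
There is $c>0$ such that for each integer $r\ge1$ there are at most $c(\log(r+1))^m$ definable families, indexed by $t\in T$, of $r$-charts $(0,1)^m\to X_t$ whose ranges cover $X_t$ for every $t$.
\end{thm}

\subsection{Optimality}

The order of growth in Theorem \ref{thm:log} cannot be improved, even for semi-algebraic families.

\begin{prop}\label{prop:lower}
Let $m,r\ge1$ and $t=2^{-r}$. Any collection of $r$-charts with domain $(0,1)^m$ covering
\[
H_t=\{(x,y)\in(0,1)^m\times(0,1)^m: x_1y_1=\dots=x_my_m=t\}
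\]
has at least $(8m)^{-m}(\log(r+1))^m$ members.
\end{prop}

In Section 3 we deduce Theorem \ref{thm:cpw} from Theorem \ref{thm:log} and prove Proposition \ref{prop:lower}, which is not used elsewhere. Theorem \ref{thm:log} is proved in Section 4.

\section{Proofs of the polynomial bound and of optimality}

\subsection{Proof of \ref{thm:cpw}, assuming \ref{thm:log}}

Cover $(0,1)^m$ by $(2r-1)^m$ open subcubes of side $1/r$. Restrict each $r$-chart to each subcube and rescale to $(0,1)^m$. For $|\nu|\le r$ the $\nu$th derivative of the resulting map is bounded by $\nu!\,r^{-|\nu|}\le1$. There are $O((r\log(r+1))^m)$ such maps. Repeating some if necessary, we obtain the theorem with $d=m+1$. \qed

\subsection{Proof of \ref{prop:lower}}

Take an $r$-chart of $H_t$ and restrict its components $x_i,y_i$ to a line parallel to a coordinate axis. Let $P(\zeta),Q(\zeta)$ be their Taylor polynomials of degree $r$ at some point. The coefficients of $P$ and $Q$ have modulus at most $1$. Since $x_iy_i=t$, the polynomial $PQ-t$ has only terms of degree $l>r$, with coefficients of modulus at most $l+1\le2^l$. For complex $|\zeta|<1/4$ we therefore have
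\[
|P(\zeta)|<2,\qquad |P(\zeta)Q(\zeta)-t|<\sum_{l>r}2^{-l}=t .
\]
So $P$ has no zero on this disc, and $h=\log(2/|P|)$ is positive and harmonic there. Harnack's inequality gives $|\nabla h(0)|\le8h(0)$. Thus all first partial derivatives of $\log\log(2/x_i)$ on $(0,1)^m$ are bounded by $8$.

It follows that the map $(x,y)\mapsto(\log\log(2/x_i))_{i\le m}$ sends the range of the chart into a cube of side $8m$. It sends $H_t$ onto a cube of side $\log(r+1)$, and we conclude by comparing volumes. \qed

\section{Proof of the $C^r$-parameterization theorem}

We introduce sorted monomial cells in \ref{sec:cells} and make all the estimates in \ref{sec:est}. In \ref{sec:main} we state that definable families are finite unions of analytic images of such cells and derive Theorem \ref{thm:log}. That statement, which involves neither $r$ nor derivatives, is proved in \ref{sec:prep}. The set $T$ is fixed throughout, and $C_t$ denotes the fibre over $t$ of a set $C\subset T\times\R^N$.

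\subsection{Monomial cells}\label{sec:cells}

A \emph{monomial} is a function $a(t)y^\mu$ on $T\times(0,\infty)^N$, with $a:T\to(0,\infty)$ definable and $\mu\in K^N$. A \emph{monomial set} is a subset of $T\times(0,1)^N$ given by a finite Boolean combination of inequalities $M<M'$ between monomials. For $N=0$ these are exactly the definable subsets of $T$.

\begin{defn}
Every definable subset of $T$ is a \emph{monomial cell}. If $B\subset T\times(0,1)^{N-1}$ is a monomial cell, then so is
\[
\{(v,(1-z)\alpha(v)+z\beta(v)): v\in B,\ 0<z<1\}\subset T\times(0,1)^N
\]
in each of the following cases:
\begin{itemize}
\item[(i)] $\alpha$ and $\beta$ are the same monomial, and $\beta<1$ on $B$;
\item[(ii)] $\beta$ is a monomial, $\alpha$ is a monomial or $0$, and $\alpha<\beta\le1$ on $B$.
\end{itemize}
We call $\alpha,\beta$ the \emph{walls} of the coordinate $y_N$, and in case (ii) we call that coordinate \emph{free}. A monomial cell is \emph{sorted} if $y_1\ge y_2\ge\dots\ge y_N$ at all its points.
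\end{defn}

\begin{lem}\label{lem:cells}
Every monomial set is a finite union of monomial cells.
\end{lem}

\begin{proof}
This is Fourier--Motzkin elimination, written multiplicatively. We use induction on $N$, the case $N=0$ being clear. As $K$ is a field, each defining inequality which depends on $y_N$ can be written as $y_N<M$ or $y_N>M$, with $M$ a monomial in the other variables. Let $S$ consist of these $M$ and of $1$. By induction, $T\times(0,1)^{N-1}$ is a finite union of monomial cells on each of which the remaining inequalities, and all inequalities between members of $S$, have constant truth value. Over such a cell the given set is a union of graphs of members of $S$ and of bands between consecutive members of $S\cup\{0\}$.
\end{proof}

Let $C$ be a monomial cell with walls $\alpha_j,\beta_j$, and suppose $C_t\ne\emptyset$. The \emph{standard map} $\psi:(0,1)^N\to C_t$ is defined recursively by
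\[
\psi_j=(1-z_j)\,\alpha_j(t,\psi_1,\dots,\psi_{j-1})+z_j\,\beta_j(t,\psi_1,\dots,\psi_{j-1}).
\]
It is onto, analytic in $z$ and definable in $(t,z)$. It depends only on those $z_j$ for which $y_j$ is free, and there are $\dim C_t$ of these.

For an integer $l\ge1$ put $C^{1/l}=\{(t,y_1^{1/l},\dots,y_N^{1/l}):(t,y)\in C\}$. This is the monomial cell obtained by replacing each wall $a(t)y^\mu$ with $a(t)^{1/l}y^\mu$. In particular \emph{its walls have the same exponents as those of $C$}, and it is sorted if $C$ is.

\subsection{Estimates on sorted cells}\label{sec:est}

The next lemma is the only place where sorting is used.

\begin{lem}\label{lem:key}
Let $C$ be a sorted monomial cell. There is $\eps>0$, depending only on $N$ and the exponents of the walls, with the following property. Let $\psi$ be the standard map of a nonempty fibre, let $z\in(0,1)^N$ and $0<\delta\le1$, and put
\[
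y=\psi(z),\qquad \rho_j=1-z_j+\delta,\qquad \sigma_j=1-y_j+\delta .
\]
Then the germ at $0$ of $\Psi_j(\zeta)=\psi_j(z_1+\rho_1\zeta_1,\dots,z_N+\rho_N\zeta_N)$ extends holomorphically to the polydisc $\|\zeta\|<\eps y_j$, and there
\[
|\Psi_j|\le y_j(1+\sigma_j/2).
\]
\end{lem}

\begin{proof}
Implied constants will depend only on $N$ and the exponents. We start with $\eps=1$ and decrease it finitely many times. Put $\eta_j=\sigma_j\|\zeta\|/y_j$. We show by induction on $j$ that $\Psi_j$ is holomorphic for $\|\zeta\|<\eps y_j$ and satisfies
\begin{equation}\label{eq:key}
\Psi_j=y_j\,(1+O(\eta_j)).
\end{equation}
Since $\eta_j<\eps\sigma_j$ on this polydisc, a last decrease of $\eps$ then gives the lemma.

Let $\|\zeta\|<\eps y_j$. For $i<j$ we have $y_i\ge y_j$, so the induction hypothesis applies to $\Psi_i$ at $\zeta$, and $\eta_i\le\eta_j\le2\eps$. Hence $\Psi_i/y_i=1+O(\eta_j)$. If $\eps$ is small, the principal branch of a fixed product $\prod_{i<j}(\Psi_i/y_i)^{\mu_i}$ is holomorphic and is also $1+O(\eta_j)$. The two walls of $y_j$, evaluated at $(t,\Psi_1,\dots,\Psi_{j-1})$, are therefore holomorphic functions
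\[
A=\alpha\,(1+O(\eta_j)),\qquad B=\beta\,(1+O(\eta_j)),
\]
where $0\le\alpha\le\beta\le1$ are their values at $\zeta=0$. (For $j=1$ they are constant.) Now
\[
\Psi_j=(1-z_j)A+z_jB+\rho_j\zeta_j(B-A).
\]
The numbers $(1-z_j)\alpha$ and $z_j\beta$ are nonnegative with sum $y_j$, so the first two terms add up to $y_j(1+O(\eta_j))$. For the third, note that $\rho_j\le2$, that $B-A=\beta-\alpha+O(\eta_j)$, and that
\[
\rho_j(\beta-\alpha)=(\beta-y_j)+\delta(\beta-\alpha)\le\sigma_j .
\]
Its modulus is thus at most $\sigma_j\|\zeta\|+O(\|\zeta\|\eta_j)=O(y_j\eta_j)$, which proves \eqref{eq:key}.
\end{proof}

\begin{prop}\label{prop:est}
Let $C$ be a sorted monomial cell and let $F$ be an $\R^n$-valued map, analytic on a neighbourhood of the closure of $\bigcup_tC_t$. There is $\lambda>0$ with the following property. Let $r\ge1$, let $\psi$ be the standard map of a nonempty fibre of $C^{1/(2r)}$, and put $f=F(\psi_1^{2r},\dots,\psi_N^{2r})$. Then for $z\in(0,1)^N$ and $1\le|\nu|\le r$,
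\[
\|f^{(\nu)}(z)\|\le\nu!\prod_{j=1}^N\bigl(\lambda(1-z_j+1/r)\bigr)^{-\nu_j}.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:key} to $C^{1/(2r)}$ with $\delta=1/r$. The exponents are those of $C$, so $\eps$ does not depend on $r$. For $\|\zeta\|<\eps y_j$ we have
\[
|\Psi_j|^{2r}\le y_j^{2r}e^{r\sigma_j}=e\,y_j^r\,(y_je^{1-y_j})^r\le e\,y_j^r .
\]
By the Cauchy inequalities, for $|\nu|\le r$ the coefficient of $\zeta^\nu$ in $\Psi_j^{2r}$ has modulus at most $e\,y_j^r(\eps y_j)^{-|\nu|}\le e\,\eps^{-|\nu|}$. Let $Q$ be the Taylor polynomial of degree $r$ at $0$ of $(\Psi_1^{2r},\dots,\Psi_N^{2r})$. Summing geometric series, we get
\begin{equation}\label{eq:Q}
\|Q(\zeta)-Q(0)\|\le e\bigl((1-\lambda/\eps)^{-N}-1\bigr)\qquad\text{for }\|\zeta\|<\lambda<\eps .
\end{equation}

By compactness there is $\kappa>0$ such that, for every $w\in\bigcup_tC_t$, the germ of $F-F(w)$ at $w$ extends holomorphically to the polydisc of radius $\kappa$ about $w$ and is bounded by $1$ there. This applies to $w=Q(0)$. Choose $\lambda$, depending only on $\eps,\kappa,N$, so that the right side of \eqref{eq:Q} is less than $\kappa$. Then $F\circ Q-f(z)$ is holomorphic and bounded by $1$ for $\|\zeta\|<\lambda$. Moreover $F\circ Q$ agrees to order $r$ at $0$ with $f(z_1+\rho_1\zeta_1,\dots,z_N+\rho_N\zeta_N)$. The Cauchy inequalities now give $\rho^\nu\|f^{(\nu)}(z)\|/\nu!\le\lambda^{-|\nu|}$ for $1\le|\nu|\le r$.
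\end{proof}

\subsection{Sorted covers and the proof of Theorem \ref{thm:log}}\label{sec:main}

The following will be proved in \ref{sec:prep}.

\begin{prop}\label{prop:cover}
Let $\{X_t\}$ be as in Theorem \ref{thm:log}. There are finitely many pairs $(C,F)$ as in Proposition \ref{prop:est} such that each $C$ has at most $m$ free coordinates, each $F$ is definable on $\bigcup_tC_t$, and $X_t$ is the union of the sets $F(C_t)$ for every $t\in T$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Fix one of these pairs, take $\lambda$ from Proposition \ref{prop:est}, and put $\gamma=\sqrt{1+\lambda}$. For the integers $l\ge0$ with $\gamma^l<r+1$, let
\[
I_l=\{s\in(0,1):\gamma^l<r(1-s)+1<\gamma^{l+2}\}.
\]
These are $O(\log(r+1))$ nonempty open intervals covering $(0,1)$. The length of $I_l$ is at most $\lambda\gamma^l/r$, which is less than $\lambda(1-s+1/r)$ for every $s\in I_l$.

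If $C_t\neq\emptyset$, the corresponding map $f$ of Proposition \ref{prop:est} has range $F(C_t)\subset X_t$. It is analytic in $z$ and definable in $(t,z)$. It depends only on the free variables, so, after adding or deleting dummy variables, we may take its domain to be $(0,1)^m$. Restrict it to each box $I_{l_1}\times\dots\times I_{l_m}$ and rescale to $(0,1)^m$. By Proposition \ref{prop:est} the resulting maps are $r$-charts, the bound for $\nu=0$ being automatic. There are $O((\log(r+1))^m)$ of them and they cover $F(C_t)$. If $C_t=\emptyset$, we use instead constant maps whose value is a definably chosen point of $X_t$. Taking all the pairs $(C,F)$ together proves the theorem.
\end{proof}

\subsection{Preparation and the proof of Proposition \ref{prop:cover}}\label{sec:prep}

We quote the Main Theorem of \cite{M} in the form in which it is recalled in \cite[Proposition 4.4.2]{CPW}, omitting properties of $\theta$ that we do not need.

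\begin{thm}[Miller]\label{thm:miller}
Let $\mathcal G$ be a finite set of bounded definable functions on a definable set $X\subset\R^{l}\times\R$, with coordinates $(v,x)$. Then $X$ has a finite partition into definable cells $D$, each with the following property. On the projection $B\subset\R^l$ of $D$ there are definable functions $\theta,a_1,\dots,a_s$, with $\theta$ continuous and its graph disjoint from $D$, and there are $\mu_1,\dots,\mu_s\in K$, such that the map $b$ with components
\[
b_j(v,x)=a_j(v)\,|x-\theta(v)|^{\mu_j}
\]
is bounded on $D$, and each $g\in\mathcal G$ equals $b_j\cdot G(b)$ on $D$ for some $j$ and some $G$ which is analytic and nowhere zero on a neighbourhood of the closure of $b(D)$.
\end{thm}

Let $P$ be a monomial set. Call a function on $P$ \emph{regular} if it equals $U(M)$, where $M$ is a tuple of monomials bounded on $P$ and $U$ is analytic on a neighbourhood of the closure of $M(P)$. Regular functions are bounded. A \emph{unit} is a regular function $u$ with $\inf|u|>0$. A function is \emph{normal} if it is identically zero or is a monomial times a unit. These properties survive restriction to a monomial subset and the addition of a dummy variable. We need three observations.

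\begin{itemize}
\item[(a)] \emph{If $u$ is a tuple of regular functions and $G$ is analytic near $\overline{u(P)}$, then $G(u)$ is regular. It is a unit if $G$ has no zero on $\overline{u(P)}$.} Indeed, after merging the lists of monomials we have $u=U(M)$, and $U$ maps $\overline{M(P)}$ into the compact set $\overline{u(P)}$.

\item[(b)] \emph{Products of normal functions, reciprocals of nonzero ones, and powers of positive ones with exponent in $K$ are normal. A bounded normal function is regular.} This follows from (a), since $Mu$ with $u$ a unit is bounded only if $M$ is.

\item[(c)] \emph{If $p,q\ge0$ are normal, then $P$ is the union of two monomial sets on each of which $p+q$ is normal.} We may suppose that $p=Mu$ and $q=M'u'$ with positive units $u,u'$. Where $M\le M'$ we have $p+q=M'\,(u'+uM/M')$. The bracket is regular and at least $u'$, hence a unit. The case $M'<M$ is symmetric.
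\end{itemize}

\begin{lem}\label{lem:mono}
Let $X\subset T\times(0,1)^n$ be definable, with fibres of dimension at most $m$, and let $\mathcal G$ be a finite set of definable functions on $X$. Then $X$ is covered by the images of finitely many definable maps $\pi:P\to X$ which preserve $t$, such that $P\subset T\times(0,1)^m$ is a monomial set and $g\circ\pi$ is normal for every $g\in\mathcal G$.
\end{lem}

\begin{proof}
We use induction on $n$, for all $m$ at once. We are free to partition $X$ into finitely many nonempty definable pieces. If $n=0$, we may suppose that each $g$ has constant sign, so that $g$ is zero or is $\pm1$ times a monomial, and we take the projection $X\times(0,1)^m\to X$.

Let $n\ge1$. Partition $X$ according to which $g$ satisfy $|g|>1$, and replace those $g$ by $1/g$. By (b), this reduces us to the case of bounded functions. We may then suppose that $X$ is one of the cells of Theorem \ref{thm:miller}, with projection $B\subset T\times(0,1)^{n-1}$. If $X$ is a graph over $B$, we regard the $g$ as functions on $B$ and apply the induction hypothesis.

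Otherwise $X$ is a band over $B$. Then $m\ge1$ and the fibres of $B$ have dimension at most $m-1$. The sign of $x-\theta(v)$ is constant on the connected set $X$, so
\[
X=\bigl\{\bigl(v,\ \theta(v)\pm(p(v)+q(v)z)\bigr):v\in B,\ 0<z<1\bigr\}
\]
for a fixed sign and definable functions $p\ge0$ and $q>0$. Apply the induction hypothesis, with $m-1$ in place of $m$, to $B$ and the functions $p,q,a_1,\dots,a_s$. Let $\pi':P'\to B$ be one of the resulting maps. By (c), $P'\times(0,1)$ is the union of two monomial sets $P$ on which the positive function
\[
w=p\circ\pi'+(q\circ\pi')\,z
\]
is normal. On each of them put $\pi=(\pi',\theta\circ\pi'\pm w)$. The maps so obtained cover $X$. The functions $b_j\circ\pi=(a_j\circ\pi')\,w^{\mu_j}$ are bounded, and so by (b) they are both normal and regular. By (a), each $G(b\circ\pi)$ is a unit. Hence each $g\circ\pi$ is normal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
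Apply Lemma \ref{lem:mono} to $X=\{(t,x):t\in T,\ x\in X_t\}$ and the coordinate functions $x_1,\dots,x_n$. Let $\pi:P\to X$ be one of the resulting maps. By (b) the functions $x_i\circ\pi$ are regular, so
\[
\pi(t,z)=(t,F(M(t,z)))
\]
for a tuple $M=(M_1,\dots,M_s)$ of bounded monomials and a map $F$ analytic near $\overline{M(P)}$. After multiplying the $M_i$ by constants and adjusting $F$, we have $M(P)\subset(0,1)^s$. Put $N=m+s$. The graph
\[
Y=\{(t,z,M(t,z)):(t,z)\in P\}\subset T\times(0,1)^N
\]
is a monomial set with fibres of dimension at most $m$. Regard $F$ as a function of all $N$ coordinates. It is analytic near the closure of $\bigcup_tY_t$, it is definable on $\bigcup_tY_t$ because $\pi$ and $M$ are definable, and $F(Y_t)=\pi(P)_t$.

Now cover $Y$ by the $N!$ monomial subsets on which the $N$ coordinates occur in a given weakly decreasing order. For each subset, permute the coordinates, and the arguments of $F$, so that this order becomes $y_1\ge\dots\ge y_N$. Then apply Lemma \ref{lem:cells}, discarding empty cells. The resulting cells are sorted, and they have at most $m$ free coordinates since their fibres have dimension at most $m$.
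\end{proof}

This completes the proofs of Theorems \ref{thm:log} and \ref{thm:cpw}.

\end{document}
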